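\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ham}{ham}

\title{The circular law under adversarial perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
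\maketitle

\begin{abstract}
We prove a non-Hermitian counterpart of eigenvalue interlacing. Let $X$ be an arbitrary $n\times n$ matrix plus a noise matrix with independent entries, which may be discrete, polynomially small, and sparse with density $p$. With high probability, for every $k$ and \emph{every} matrix that differs from $X$ in $k$ entries, the linear eigenvalue statistics of the two matrices agree up to $O(kp^{-1}\log^2 n)$, at all polynomial scales. The positions and the values of the new entries are unrestricted and may depend on the noise. For noise with a bounded density the error is $O(k\log n)$, which is optimal. It follows that the sparse circular law survives any $o(np/\log^2n)$ adversarial changes, and that the local circular law survives $k$ such changes down to a nearly optimal scale. We also show that a shift of any rank, chosen from a space of dimension $n/\mathrm{polylog}(n)$ after dense noise is revealed, acts on the spectrum as if it were independent of the noise. The main step is a bound on the product of the small singular values that is uniform over a continuum of perturbations.
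\end{abstract}

\section{Introduction}

Let $\lambda_1(B),\dots,\lambda_n(B)$ denote the eigenvalues of an $n\times n$ matrix $B$, listed with multiplicity. Its empirical spectral distribution (ESD) and its linear statistics are
\[
L_B:=\frac1n\sum_{i=1}^n\delta_{\lambda_i(B)},\qquad
\Sigma_f(B):=\sum_{i=1}^n f(\lambda_i(B)).
\]
The circular law $\mu_{\rm circ}$ is the uniform probability measure on the unit disk.

After the work of Girko \cite{Gi}, Bai \cite{Bai}, G\"otze and Tikhomirov \cite{GT} and others, Tao and Vu \cite{TV} showed that $\mu_{\rm circ}$ is the limiting ESD for all normalized i.i.d.\ matrices of finite variance. For sparse matrices with $np_n$ non-zero entries per row on average, Wood \cite{Wo} treated polynomially growing $np_n$, and Basak and Rudelson \cite{BR} reached $np_n\gg\log^2n$. The optimal condition was found by Rudelson and Tikhomirov; a second proof is in \cite{SSS1}.

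\begin{thm}[Sparse circular law \cite{RT}]\label{thm:RT}
Let $\xi$ be a real random variable with zero mean and unit variance. Let $A_n=(\delta_{ij}\xi_{ij})_{i,j=1}^n$, where the $\xi_{ij}$ are copies of $\xi$, the $\delta_{ij}$ are Bernoulli with mean $p_n$, and all these variables are independent. If $np_n\to\infty$, then the ESD of $A_n/\sqrt{np_n}$ converges weakly to $\mu_{\rm circ}$, in probability.
\end{thm}

Limit laws are now also known for bounded $np_n$ \cite{SSS2}, for random regular digraphs of fixed degree \cite{HH}, and for sparse variance profiles with continuous entries \cite{HS}.

This paper concerns the stability of such laws. For Hermitian matrices the matter is settled by interlacing, which gives
\begin{equation}\label{eq:herm}
|\Sigma_f(B)-\Sigma_f(X)|\le \rank(B-X)\,\|f'\|_{L^1(\R)}
\end{equation}
(see \cite[Theorem A.43]{BS}). As discussed in \cite[Remark 1.5]{BR}, nothing of this kind holds for general matrices. One entry in the corner of a nilpotent Jordan block moves all $n$ eigenvalues to the unit circle. Making $X$ random does not restore \eqref{eq:herm} either. If the entries of $X$ have a joint density, then almost surely its last row can be replaced so as to produce any prescribed spectrum, by the pole placement theorem \cite{Won}.

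For this reason, the known results on perturbations of non-Hermitian random matrices, such as \cite{TV,Wo,OW}, take the perturbation to be independent of the noise. The closest to the present paper is the rank comparison principle of O'Rourke and Wood \cite[Theorem 2.6]{OW}. It compares two matrices through the interlacing of singular values, once the smallest singular values of their shifts are under control. If the perturbation is chosen from a finite list, one can try to obtain this control by a union bound. For arbitrary values it is false, since one entry typically suffices to turn a given complex number into an eigenvalue. Adversarial changes have been studied for random graphs \cite{SV} and for the rank of random matrices \cite{FLM}. We know of no earlier result of this type for the ESD of a non-Hermitian matrix.

We show that a version of \eqref{eq:herm} does hold for random $X$, simultaneously for all $B$, if the rank is replaced by the Hamming distance
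\[
\ham(B,X):=\#\{(i,j):B_{ij}\ne X_{ij}\}.
\]
The assumption on $X$ is expressed through the L\'evy concentration function $\cL(\zeta,t):=\sup_{w\in\C}\P(|\zeta-w|\le t)$.

\begin{dfn}\label{dfn:noisy}
Let $R\ge n\ge4$ and $\alpha\in(0,1)$. An $n\times n$ random matrix $X=M+N$ is \emph{$(R,\alpha)$-noisy} if $M$ is a deterministic complex matrix, the entries of $N$ are independent, and
\[
\cL(N_{ij},1/R)\le\alpha\qquad\text{for all } i\ne j.
\]
For such a matrix we put
\[
\Omega_R:=\{\|N\|\le R\},\qquad \Lambda:=\log R+\frac{\log^2R}{\log(1/\alpha)}.
\]
\end{dfn}

Here $\|\cdot\|$ is the operator norm. No bound on $M$ is assumed. We write $\D_R$ for the closed disk of radius $R$ about the origin, and $\|\Delta f\|_1$, $\|\Delta f\|_\infty$ for the $L^1$ and $L^\infty$ norms of the Laplacian of $f$. Our main result is as follows.

\begin{thm}\label{thm:main}
There is an absolute constant $C_{\ref{thm:main}}$ with the following property. Let $X$ be $(R,\alpha)$-noisy. Then, with probability at least $\P(\Omega_R)-R^{-1}$, the inequality
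\begin{equation}\label{eq:main}
|\Sigma_f(B)-\Sigma_f(X)|\le C_{\ref{thm:main}}\,\Lambda\,\ham(B,X)\,\|\Delta f\|_1+R^{-1}\|\Delta f\|_\infty
\end{equation}
holds simultaneously for all complex $n\times n$ matrices $B$ and all $f\in C^2(\C)$ supported in $\D_R$.
\end{thm}

In applications $R$ is a fixed power of $n$, and the last term of \eqref{eq:main} is negligible. Then $\Lambda=O(p^{-1}\log^2n)$ if $\alpha=1-p$, and $\Lambda=O(\log n)$ if $\alpha\le n^{-c}$. Like $\|f'\|_{L^1(\R)}$, the norm $\|\Delta f\|_1$ is invariant under dilations. So \eqref{eq:main} acts as interlacing does at every scale. For instance, if a disk of radius $r\ge R^{-1/2}$ inside $\D_{R/2}$ contains $t$ eigenvalues of one of the two matrices, then the concentric disk of radius $2r$ contains at least $t-O(\Lambda\ham(B,X))$ eigenvalues of the other.

The first consequence is that, in the whole range of sparsity considered in \cite{BR}, the circular law holds uniformly on a Hamming ball around the random matrix.

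\begin{cor}\label{cor:global}
Consider one of the following two models.
\begin{enumerate}
\item[(i)] $X_n=A_n/\sqrt{np_n}$, with $A_n$ as in Theorem \ref{thm:RT}. Set $q_n:=p_n$.
\item[(ii)] $X_n$ is the adjacency matrix of the directed Erd\H os--R\'enyi graph with edge probability $p_n$, divided by $\sqrt{np_n(1-p_n)}$. Set $q_n:=\min\{p_n,1-p_n\}$.
\end{enumerate}
If $1\le k_n=o(nq_n/\log^2n)$, then for every bounded continuous $g$,
\[
\sup_{B:\ \ham(B,X_n)\le k_n}\Big|\int g\,dL_B-\int g\,d\mu_{\rm circ}\Big|\longrightarrow0
\]
in probability. The convergence is almost sure whenever that of $L_{X_n}$ is.
\end{cor}

In particular, with probability tending to one, all these matrices have an eigenvalue with real part at least $1-o(1)$. Thus, for fixed $\gamma<1$, the system $\dot u=(X_n-\gamma)u$ cannot be stabilized by retuning $k_n$ of its coefficients.

The second consequence concerns the local circular law of Bourgade, Yau and Yin \cite{BYY}.

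\begin{cor}\label{cor:local}
Let $\sqrt n\,X_n$ have i.i.d.\ entries with a fixed real sub-Gaussian law of zero mean and unit variance. Fix $|z_0|<1$, $\beta\in(0,1/2]$, $\varepsilon>0$, and a smooth compactly supported $f\ge0$. Put $f_n(z):=f(n^\beta(z-z_0))$. With probability $1-O(n^{-3})$, all matrices $B$ satisfy
\begin{equation}\label{eq:local}
\Big|\Sigma_{f_n}(B)-n\int f_n\,d\mu_{\rm circ}\Big|\le n^\varepsilon+C\ham(B,X_n)\log^2n,
\end{equation}
where $C$ depends only on $f$ and on the law of the entries.
\end{cor}

\begin{rmk}[Optimality]
For $\alpha\le n^{-c}$ the order $k\log n$ in \eqref{eq:main}, with $k=\ham(B,X)$, cannot be improved. Let $M=0$ and let the $N_{ij}$ be uniform on $\D_{n^{-2}}$. Then $X$ is $(n^3,n^{-2})$-noisy and $\|X\|\le1/n$. Add $1$ to $k$ diagonal entries to obtain $B$. By Gershgorin's theorem, $B$ has $k$ eigenvalues within $1/n$ of $1$ and $n-k$ eigenvalues in $\D_{1/n}$. Let $f$ be a smoothing of $\log(1/|z|)$ that is constant on $\D_{1/n}$ and vanishes outside $\D_{1/2}$, with $\|\Delta f\|_1=O(1)$ and $\|\Delta f\|_\infty=O(n^2)$. Then $\Sigma_f(X)-\Sigma_f(B)=k(\log n+O(1))$.

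For $q_n$ of order one, the range of $k_n$ in Corollary \ref{cor:global} is optimal up to the factor $\log^2n$, since $k$ large diagonal entries send $k$ eigenvalues away from the unit disk.
\end{rmk}

\begin{rmk}[What remains open]
Some dependence on the sparsity is needed in \eqref{eq:main}. Noise of density $n^{-2}$ vanishes with probability bounded below, and $M$ may be a Jordan block. However, we do not expect the factor $p^{-1}$ to be sharp. It is plausible that Corollary \ref{cor:global} holds for all $k_n=o(n)$ as soon as $nq_n\to\infty$. We do not prove this. Our argument uses the randomness of a single row, and it gives nothing when $nq_n=O(\log^2n)$.
\end{rmk}

The method also applies to perturbations of full rank. These change the limit law, and the right statement is that their dependence on the noise can be ignored.

\begin{thm}\label{thm:decouple}
There is an absolute constant $C_{\ref{thm:decouple}}$ with the following property. Let $X$ be $(R,\alpha)$-noisy and let $X'$ be an independent copy of $X$. Let $\cE$ be a deterministic linear space of $n\times n$ matrices of complex dimension $k\ge1$. Then, with probability at least $1-2\P(\Omega_R^c)-R^{-1}$,
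\[
|\Sigma_f(X+E)-\Sigma_f(X'+E)|\le C_{\ref{thm:decouple}}\big(k\Lambda+\sqrt{nk}\,\log^{3/2}R\big)\|\Delta f\|_1+R^{-1}\|\Delta f\|_\infty
\]
for all $E\in\cE$ with $\|E\|\le R$ and all $f\in C^2(\C)$ supported in $\D_R$.
\end{thm}

For dense i.i.d.\ noise and fixed $f$, the right side is $o(n)$ when $k=o(n/\log^3n)$. If $E$ is any measurable function of $X$, then $X'+E$ has a shift independent of its noise, which is the setting of the universality principle of \cite{TV}. The dimension cannot be raised to $n$: by a theorem of Friedland \cite{Fr}, a diagonal $E$ depending on $X$ can give $X+E$ any spectrum at all.

\subsection*{Outline of the paper}
Section \ref{sec:outline} splits the logarithm of the characteristic polynomial into two parts and states a bound for each. The contribution of the small singular values is the subject of Theorem \ref{thm:small}, whose proof occupies Sections \ref{sec:resolvent}--\ref{sec:small}. Section \ref{sec:resolvent} shows that if this contribution is large, then the resolvent is large in many directions. Section \ref{sec:row} turns these directions into linear constraints on one row. Section \ref{sec:net} constructs a net for the constraints, and Section \ref{sec:small} takes the union bound. The remaining singular values are treated in Section \ref{sec:trunc}. The results stated above are derived in Section \ref{sec:final}.

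\section{Preliminaries and Proof Outline}\label{sec:outline}

Throughout, $R\ge n\ge4$, and
\[
\eta:=R^{-7},\qquad \rho:=R^{-9}.
\]
We write $B-z$ for $B-zI$, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, $P_V$ for the orthogonal projection onto $V$, and $\preceq$ for the order on Hermitian matrices. Singular values are listed in non-increasing order. The starting point is Girko's identity \cite{Gi},
\begin{equation}\label{eq:girko}
\Sigma_f(B)=\frac1{2\pi}\int_\C\Delta f(z)\log|\det(B-z)|\,d^2z,\qquad f\in C_c^2(\C).
\end{equation}

Since the entries of $B$ may be arbitrarily large, we measure singular values on the graph of $B$. Let
\[
\Gamma_B:=\{(v,Bv):v\in\C^n\}\subset\C^{2n},\qquad \Pi_z(v,u):=u-zv .
\]
Let $F_B(z):\Gamma_B\to\C^n$ be the restriction of $\Pi_z$, and let $\sigma_1(z)\ge\dots\ge\sigma_n(z)$ be its singular values. These are the singular values of $(B-z)(I+B^*B)^{-1/2}$. From $\|\Pi_z\|=\sqrt{1+|z|^2}$ and $\|\Pi_z-\Pi_w\|=|z-w|$ we get
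\begin{equation}\label{eq:sigma}
\sigma_1(z)\le2R\quad\text{for }|z|\le R+1,\qquad |\sigma_i(z)-\sigma_i(w)|\le|z-w| .
\end{equation}
Define the \emph{truncated determinant} and the \emph{deficit} by
\[
U_B(z):=\sum_{i=1}^n\log\max\{\sigma_i(z),\eta\},\qquad
\ell_B(z):=\sum_{i=1}^n\log_+\frac{\eta}{\sigma_i(z)},
\]
where $\log_+:=\max\{\log,0\}$. Then
\begin{equation}\label{eq:split}
\log|\det(B-z)|=\tfrac12\log\det(I+B^*B)+U_B(z)-\ell_B(z).
\end{equation}
Terms that do not depend on $z$ contribute nothing to \eqref{eq:girko}. So we only need to compare $\ell_B(z)$ with the finite number
\[
\ell_B^*:=\inf_{w\in\D_R}\ell_B(w).
\]
The deficit is infinite at the eigenvalues. We therefore discard a small set of points, which is allowed to depend on $B$.

\begin{dfn}
Consider $\det(B-z)$ and all those $(n-1)\times(n-1)$ minors of $B-z$ that do not vanish identically in $z$. A point is \emph{regular} for $B$ if its distance from every zero of these polynomials is at least $\eta$.
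\end{dfn}

There are at most $n+n^2(n-1)\le n^3$ such zeros. Hence the irregular points have area at most $\pi R^{-11}$.

\begin{lem}[Comparison lemma]\label{lem:compare}
Let $B_1,B_2$ be $n\times n$ matrices and $K\ge0$. Assume that
\begin{enumerate}
\item[(i)] $|U_{B_1}-U_{B_2}|\le K$ on $\D_R$;
\item[(ii)] for $B\in\{B_1,B_2\}$, one has $\ell_B(z)\le\ell_B^*+K$ at every $z\in\D_R$ that is regular for $B$.
\end{enumerate}
Then every $f\in C^2(\C)$ supported in $\D_R$ satisfies
\[
|\Sigma_f(B_1)-\Sigma_f(B_2)|\le K\|\Delta f\|_1+R^{-1}\|\Delta f\|_\infty .
\]
\end{lem}

\begin{proof}
Let $B\in\{B_1,B_2\}$. On $\D_R$ each summand of $U_B$ lies in $[\log\eta,\log2R]$, an interval of length at most $9\log R$. If $z,w\in\D_R$ are not eigenvalues, then \eqref{eq:split} gives
\[
\ell_B(z)-\ell_B(w)=U_B(z)-U_B(w)+\sum_i\log\frac{|w-\lambda_i(B)|}{|z-\lambda_i(B)|}
\le9n\log R+\sum_i\frac{2R}{|z-\lambda_i(B)|}.
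\]
The same bound therefore holds for $\ell_B(z)-\ell_B^*$. The integral of $|z-\lambda|^{-1}$ over a set of area at most $\pi r^2$ is at most $2\pi r$. So the integral of $\ell_B-\ell_B^*$ over the irregular points of $\D_R$ is at most
\[
9\pi R^{-10}\log R+4\pi R^{-7/2}\le\pi/R .
\]
By \eqref{eq:girko} and \eqref{eq:split},
\[
\Sigma_f(B_1)-\Sigma_f(B_2)=\frac1{2\pi}\int\Delta f\cdot\big[(U_{B_1}-U_{B_2})-(\ell_{B_1}-\ell^*_{B_1})+(\ell_{B_2}-\ell^*_{B_2})\big]\,d^2z .
\]
The modulus of the right side is at most $\frac{3K}{2\pi}\|\Delta f\|_1+R^{-1}\|\Delta f\|_\infty$.
\end{proof}

\subsection{Small singular values}
Hypothesis (ii) of Lemma \ref{lem:compare} is supplied by the next theorem, which is the core of the paper.

\begin{thm}\label{thm:small}
Let $X$ be $(R,\alpha)$-noisy, and let $\cE$ be a deterministic linear space of $n\times n$ matrices of complex dimension $k\ge0$. On $\Omega_R$, outside an event of probability at most $R^{-4(k+1)}$,
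\[
\ell_B(z)\le\ell_B^*+C_{\ref{thm:small}}(k+1)\Lambda
\]
for all $B\in X+\cE$ and all $z\in\D_R$ that are regular for $B$. Here $C_{\ref{thm:small}}$ is an absolute constant.
\end{thm}

\begin{rmk}
If $\|B\|\le R/2$, then $\ell_B(R)=0$, so $\ell_B^*=0$. In this case the theorem gives
\[
\|(B-z)^{-1}\|\le\exp\big(O((k+1)\Lambda)\big)
\]
at all regular points of $\D_R$. It is important that the whole product of the small singular values obeys the same bound.
\end{rmk}

The usual estimates of the smallest singular value, as in \cite{RV,BR}, fix $z$ and show that one row is unlikely to satisfy one approximate linear equation. An adversary can always arrange for one equation to hold. We use instead that a deficit at a regular point persists on a small circle around that point. If the deficit exceeds $\ell_B^*$ by a large multiple of $m\log R$, then the approximate null vectors along this circle span at least $m$ dimensions. Some row must then satisfy about $m$ independent approximate equations. This has probability about $\alpha^m$, whatever the arithmetic structure of the coefficients.

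The equations can be extremely sensitive to the perturbation $E$, so a net in $\cE$ is of no use. We take a net in the set of equations instead. It has size $R^{O(k+1)}$, because the equations are rational functions of $O(k+1)$ parameters, of degree polynomial in $n$.

\subsection{The truncated determinant}
Hypothesis (i) of Lemma \ref{lem:compare} is a Hermitian statement, and it follows from standard arguments.

\begin{prop}\label{prop:trunc}
\emph{(i)} For all matrices $B_1,B_2$ and all $z\in\D_R$,
\[
|U_{B_1}(z)-U_{B_2}(z)|\le9\rank(B_1-B_2)\log R .
\]
\emph{(ii)} Let $X,X',\cE$ be as in Theorem \ref{thm:decouple}. With probability at least $1-R^{-2}$,
\[
|U_{X+E}(z)-U_{X'+E}(z)|\le C_{\ref{prop:trunc}}\sqrt{nk}\,\log^{3/2}R
\]
for all $z\in\D_R$ and all $E\in\cE$ with $\|E\|\le R$. Here $C_{\ref{prop:trunc}}$ is an absolute constant.
\end{prop}

\section{The structure of the resolvent: Large deficit forces large dimension}\label{sec:resolvent}

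This section is deterministic. Fix a matrix $B$ and a point $z$ that is regular for $B$. Put
\[
G(w):=(B-w)^{-1},\qquad z_l:=z+\rho\,e^{2\pi\mathrm i\,l/(n+1)},\quad l=0,\dots,n .
\]
We count the directions in which the resolvent is large by means of the matrix
\[
\cG:=\sum_{l=0}^nG(z_l)G(z_l)^* ,
\]
which is modelled on the controllability Gramian of linear systems theory (see \cite{Mo}). Let $d_B(z)$ be the number of eigenvalues of $\cG$ that are at least $R^{10}$.

\begin{prop}\label{prop:dim}
If $z\in\D_R$ is regular for $B$, then
\[
\ell_B(z)\le\ell_B^*+1+40\,d_B(z)\log R .
\]
\end{prop}

We first record that little changes between $z$ and the points $z_l$.

\begin{lem}\label{lem:stable}
If $z$ is regular for $B$ and $|w-z|\le\rho$, then $B-w$ is invertible,
\[
\tfrac12|G_{ij}(z)|\le|G_{ij}(w)|\le2|G_{ij}(z)|\quad\text{for all }i,j,
\qquad\text{and}\qquad |\ell_B(w)-\ell_B(z)|\le1 .
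\]
\end{lem}

\begin{proof}
Let $q$ be one of the polynomials in the definition of a regular point. It has at most $n$ zeros, each at distance at least $\eta$ from $z$, and $\rho/\eta\le n^{-2}$. Hence
\[
2^{-1/2}\le(1-n^{-2})^n\le|q(w)/q(z)|\le(1+n^{-2})^n\le2^{1/2}.
\]
The claims about $G$ follow from Cramer's rule. By \eqref{eq:sigma}, $|U_B(w)-U_B(z)|\le n\rho/\eta\le1/4$. So \eqref{eq:split} gives $|\ell_B(w)-\ell_B(z)|\le\frac14+\frac12\log2\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
We restrict $F_B$ to a subspace of dimension at most $2d_B(z)$ that carries the whole deficit. The volume of the restriction is the norm of a polynomial of low degree, and so it cannot vary much.

Write $F:=F_B$ and $\Gamma:=\Gamma_B$. Let $Y\subset\C^n$ be spanned by the eigenvectors of $\cG$ with eigenvalue at least $R^{10}$. Then $\|P_{Y^\perp}G(z_l)\|\le R^5$ for every $l$. Put
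\[
V:=P_\Gamma(Y\oplus Y),\qquad h:=\dim V\le\min\{n,2d_B(z)\},
\]
and let $V'$ be the orthogonal complement of $V$ in $\Gamma$. For a unit vector $y\in\C^n$, let
\[
\gamma:=F(z_l)^{-1}y=\big(G(z_l)y,\ y+z_lG(z_l)y\big).
\]
Since $P_\Gamma$ is a contraction that fixes $\gamma$,
\[
\dist(\gamma,V)\le\dist(\gamma,Y\oplus Y)\le R^5+1+(R+1)R^5\le R^7 .
\]
In other words,
\begin{equation}\label{eq:off}
\|P_{V'}F(z_l)^{-1}\|\le1/\eta .
\end{equation}

Fix an orthonormal basis $\gamma_1,\dots,\gamma_h$ of $V$ and set
\[
\Phi(w):=F(w)\gamma_1\wedge\dots\wedge F(w)\gamma_h ,
\]
with $\Phi:=1$ if $h=0$. This is a vector-valued polynomial in $w$ of degree at most $h$. Its norm is the product of the singular values of $F(w)|_V$. By interlacing, for every $w$,
\begin{equation}\label{eq:lower}
\|\Phi(w)\|\ge\prod_{i>n-h}\sigma_i(w)\ge\eta^he^{-\ell_B(w)} .
\end{equation}

Next we bound $\|\Phi(z_l)\|$ from above. Choose orthonormal bases adapted to the decompositions $\Gamma=V\oplus V'$ and $\C^n=F(z_l)V\oplus(F(z_l)V)^\perp$. In these bases
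\[
F(z_l)=\begin{pmatrix}F_{11}&F_{12}\\0&F_{22}\end{pmatrix},\qquad
P_{V'}F(z_l)^{-1}=\begin{pmatrix}0&0\\0&F_{22}^{-1}\end{pmatrix}.
\]
For $i\le n-h$, the $i$-th singular value of $F_{22}^{-1}$ is at most the $i$-th singular value of $F(z_l)^{-1}$, which is $1/\sigma_{n+1-i}(z_l)$. By \eqref{eq:off} it is also at most $1/\eta$. Therefore
\begin{align}
\|\Phi(z_l)\|=|\det F_{11}|
&\le\prod_{i=1}^n\sigma_i(z_l)\prod_{i>h}\frac1{\max\{\sigma_i(z_l),\eta\}}\notag\\
&=e^{-\ell_B(z_l)}\prod_{i\le h}\max\{\sigma_i(z_l),\eta\}
\ \le\ (2R)^he^{1-\ell_B(z)} .\label{eq:upper}
\end{align}
The last step uses \eqref{eq:sigma} and Lemma \ref{lem:stable}.

Finally, write $\Phi(w)=\sum_{t=0}^h\Phi_t\,((w-z)/\rho)^t$. As $h\le n$, discrete Fourier inversion on the $n+1$ points $z_l$ gives $\|\Phi_t\|\le\max_l\|\Phi(z_l)\|$. Since $h+1\le2^h$, it follows that
\[
\|\Phi(w)\|\le(4R/\rho)^h\max_l\|\Phi(z_l)\|\qquad\text{for all }w\in\D_R .
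\]
Together with \eqref{eq:lower} and \eqref{eq:upper}, this yields
\[
\ell_B(z)\le\ell_B(w)+1+h\log\frac{8R^2}{\rho\eta}\le\ell_B(w)+1+20h\log R .
\]
Taking the infimum over $w\in\D_R$ completes the proof.
\end{proof}

\section{Reduction to a single row}\label{sec:row}

From now until the end of Section \ref{sec:small}, $X=M+N$ and $\cE$ are as in Theorem \ref{thm:small}. We show that a large value of $d_B(z)$ places one row of $N$ near an affine subspace of large codimension. The subspace will depend only on the other rows and on a parameter
\[
\theta=(E,z,\tau)\in\Theta:=\cE\times\C\times(0,\infty).
\]

Fix $j\in[n]:=\{1,\dots,n\}$ and $\theta\in\Theta$, and define the points $z_l$ from $z$ as before. Let $W_l$ be the matrix $X+E-z_l$ with its $j$-th row deleted. Let $y_l$ be the $j$-th row of $M+E-z_l$. Set
\[
K_l:=(W_l^*W_l+\tau^2I)^{-1},\qquad
J_l:=\begin{pmatrix}I_n\\y_l\end{pmatrix}\in\C^{(n+1)\times n},
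\]
and
\begin{equation}\label{eq:T}
Q_j(\theta):=\sum_{l=0}^nJ_lK_lJ_l^*,\qquad
T_j(\theta):=Q_j(\theta)\big(Q_j(\theta)+\tfrac12R^{10}I\big)^{-1}.
\end{equation}
Then $0\preceq T_j(\theta)\preceq I$. The map $T_j(\cdot)$ does not depend on the $j$-th row of $N$. Denote that row by $x_j$, and let $\hat x_j:=(x_j,1)$, a row vector of length $n+1$.

\begin{prop}\label{prop:row}
Let $E\in\cE$, and let $z$ be regular for $B=X+E$. Then there are $j\in[n]$ and $\tau>0$ such that, for $\theta=(E,z,\tau)$,
\begin{enumerate}
\item[(i)] $T_j(\theta)$ has at least $d_B(z)$ eigenvalues in $[\frac12,1]$;
\item[(ii)] $\hat x_jT_j(\theta)\hat x_j^*\le\frac14R^{-3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j$ be the index of a longest column of $G(z)$, and put $\tau:=(2\|G(z)\|_\HS)^{-1}$. Fix $l$. Write $S:=B-z_l$ and $G:=S^{-1}$, and let $b:=\hat x_jJ_l$, which is the $j$-th row of $S$. By Lemma \ref{lem:stable},
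\begin{equation}\label{eq:G}
\|G\|\le2\|G(z)\|_\HS=\frac1\tau,\qquad
\|Ge_j\|^2\ge\frac{\|G(z)\|_\HS^2}{4n}=\frac1{16n\tau^2}.
\end{equation}
The first bound says that $\tau^2I\preceq S^*S$ and $\tau^2I\preceq SS^*$.

We have $K_l^{-1}=S^*S-b^*b+\tau^2I\preceq2S^*S$, so $K_l\succeq\frac12GG^*$. The upper left $n\times n$ block of $Q_j(\theta)$ is thus $\sum_lK_l\succeq\frac12\cG$. By interlacing, $Q_j(\theta)$ has at least $d_B(z)$ eigenvalues that are at least $\frac12R^{10}$. This proves (i).

Put $\beta:=bK_lb^*$. By the Sherman--Morrison formula,
\[
\frac\beta{1+\beta}=b(S^*S+\tau^2I)^{-1}b^*=1-\tau^2\big[(SS^*+\tau^2I)^{-1}\big]_{jj}.
\]
Using \eqref{eq:G}, we obtain
\[
\frac1{1+\beta}\ge\frac{\tau^2}2\big[(SS^*)^{-1}\big]_{jj}=\frac{\tau^2}2\|Ge_j\|^2\ge\frac1{32n}.
\]
Summing over $l$ gives $\hat x_jQ_j(\theta)\hat x_j^*\le32n(n+1)\le64R^2$. Since $T_j(\theta)\preceq2R^{-10}Q_j(\theta)$ and $128R^{-8}\le\frac14R^{-3}$, this proves (ii).
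\end{proof}

\section{Net construction}\label{sec:net}

We now cover the range of $T_j(\cdot)$. The set $\Theta$ is unbounded, and no modulus of continuity is used.

\begin{prop}\label{prop:net}
Fix $j$ and all rows of $N$ other than the $j$-th. Every subset $\cT$ of $\{T_j(\theta):\theta\in\Theta\}$ contains an $R^{-7}$-net, in the operator norm, of cardinality at most $R^{60(k+1)}$.
\end{prop}

It is a classical principle that the metric entropy of a semialgebraic set is governed by its dimension and its degree (see \cite{YC}). We derive the case we need from the bound of Warren \cite{Wa} and of Pollack and Roy \cite{PR} on sign patterns.

\begin{lem}[{\cite[Theorem 6.2.1]{Ma}}]\label{lem:signs}
Let $g_1,\dots,g_s$ be real polynomials of degree at most $D$ in $\nu$ variables, where $s\ge\nu\ge2$. As $\theta$ ranges over $\R^\nu$, the vector $(\operatorname{sign}g_i(\theta))_{i\le s}\in\{-1,0,1\}^s$ takes at most $(50Ds/\nu)^\nu$ values.
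\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:net}]
Regard $\Theta$ as a subset of $\R^\nu$, where $\nu=2k+3$. The entries of $W_l$ and $J_l$ are affine functions of $\theta$. Let
\[
\Psi:=\prod_{l=0}^n\det(W_l^*W_l+\tau^2I).
\]
By Cramer's rule, $\Psi$ and the entries of $\Psi Q_j$ are polynomials in $\theta$ of degree at most $2n(n+1)$. Put $\widetilde Q:=\Psi\cdot(Q_j+\frac12R^{10}I)$. This matrix is positive definite on $\Theta$, and
\[
T_j=\frac{\Psi Q_j\operatorname{adj}\widetilde Q}{\det\widetilde Q}.
\]
So the real and imaginary parts of the entries of $T_j$ have the form $g/g_0$. Here $g_0:=\det\widetilde Q$ is positive on $\Theta$, and $g,g_0$ are real polynomials of degree at most $2n(n+1)^2\le R^4$.

Consider the polynomials $g-tg_0$, where $g$ runs over the $2(n+1)^2$ numerators and $t$ runs over the multiples of $R^{-9}$ in $[-1,1]$. Their number $s$ is at most $R^{13}$, and $s\ge\nu$ because $k\le n^2$. By Lemma \ref{lem:signs}, they have at most
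\[
(50R^{17})^{2k+3}\le R^{60(k+1)}
\]
sign patterns.

Each ratio $g/g_0$ takes values in $[-1,1]$ on $\Theta$. If $\theta,\theta'\in\Theta$ have the same sign pattern, then each ratio differs at these two points by at most $R^{-9}$. Consequently
\[
\|T_j(\theta)-T_j(\theta')\|\le\sqrt2\,(n+1)R^{-9}\le R^{-7}.
\]
For every pattern attained by some $\theta\in\Theta$ with $T_j(\theta)\in\cT$, select one such $\theta$. The corresponding matrices $T_j(\theta)$ form the required net.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

It remains to estimate the probability attached to one point of the net. The following lemma is a quantitative form of Odlyzko's argument \cite{Od}.

\begin{lem}\label{lem:ball}
Let $m\ge3$. Let $T\succeq0$ be a deterministic $(n+1)\times(n+1)$ matrix with at least $m$ eigenvalues that are at least $\frac12$. Then, for every $j\in[n]$,
\[
\P\big(\hat x_jT\hat x_j^*\le\tfrac12R^{-3}\big)\le\alpha^{m-2}.
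\]
\end{lem}

\begin{proof}
There is a subspace $H$ of dimension $m$ with $T\succeq\frac12P_H$. On the event in question,
\[
|\hat x_jv|\le R^{-3/2}\|v\|\qquad\text{for all }v\in H .
\]
Choose a subspace $H_0\subset H$ of dimension $m-2$ whose vectors vanish in the coordinates $j$ and $n+1$. Write a basis of $H_0$ as the columns of a matrix. Let $I$ be a set of $m-2$ rows whose minor has the largest modulus; then $I\subset[n]\setminus\{j\}$. Multiplying on the right by the inverse of this submatrix gives a basis $(v^i)_{i\in I}$ of $H_0$ with $v^i_{i'}=\mathbf 1_{i=i'}$ for $i,i'\in I$. By Cramer's rule and the choice of $I$, all coordinates of $v^i$ have modulus at most one. So $\|v^i\|\le\sqrt n\le\sqrt R$, and the event implies that
\[
\Big|N_{ji}+\sum_{c\in[n]\setminus I}N_{jc}v^i_c\Big|\le\frac1R\qquad\text{for all }i\in I .
\]
Given $(N_{jc})_{c\notin I}$, these $m-2$ events are independent, and each has probability at most $\alpha$.
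\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Set
\[
m:=2+\Big\lceil\frac{65(k+1)\log R}{\log(1/\alpha)}\Big\rceil .
\]
Let $\cT_j$ be the set of those matrices $T_j(\theta)$, $\theta\in\Theta$, that have at least $m$ eigenvalues in $[\frac12,1]$. Define
\[
\mathcal A_j:=\big\{\|x_j\|\le R,\ \text{ and }\ \hat x_jT\hat x_j^*\le\tfrac14R^{-3}\text{ for some }T\in\cT_j\big\}.
\]
This is a semialgebraic condition on $N$, so $\mathcal A_j$ is measurable.

Condition on all rows of $N$ except the $j$-th. This fixes $\cT_j$, and Proposition \ref{prop:net} provides a net $\cN\subset\cT_j$. If $\mathcal A_j$ occurs, then some $T\in\cN$ satisfies
\[
\hat x_jT\hat x_j^*\le\tfrac14R^{-3}+R^{-7}(R^2+1)\le\tfrac12R^{-3}.
\]
We apply Lemma \ref{lem:ball} to each $T\in\cN$, remove the conditioning, and sum over $j$. This gives
\[
\P\Big(\bigcup_{j=1}^n\mathcal A_j\Big)\le nR^{60(k+1)}\alpha^{m-2}\le R^{-4(k+1)} .
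\]

Suppose that $\Omega_R$ occurs and none of the $\mathcal A_j$ does. Let $B\in X+\cE$, and let $z\in\D_R$ be regular for $B$. All rows of $N$ have norm at most $R$, so Proposition \ref{prop:row} forces $d_B(z)\le m-1$. By Proposition \ref{prop:dim},
\[
\ell_B(z)-\ell_B^*\le1+40(m-1)\log R\le2600\,(k+1)\Lambda .\qedhere
\]
\end{proof}

\section{The Truncated Determinant}\label{sec:trunc}

\begin{proof}[Proof of Proposition \ref{prop:trunc}]
(i) Let $r:=\rank(B_1-B_2)$. The space $\Gamma_{B_1}\cap\Gamma_{B_2}$ has dimension $n-r$. Let $t_1\ge\dots\ge t_{n-r}$ be the singular values of $\Pi_z$ on this space. For either matrix $B\in\{B_1,B_2\}$, interlacing gives $\sigma_i(z)\ge t_i\ge\sigma_{i+r}(z)$. By \eqref{eq:sigma},
\[
r\log\eta\le U_B(z)-\sum_{i=1}^{n-r}\log\max\{t_i,\eta\}\le r\log2R .
\]
The claim follows, since $\log(2R/\eta)\le9\log R$.

(ii) We first check that $U_B(z)$ is Lipschitz in $B$. For $v\ne0$, the unit vectors in the directions of $(v,Bv)$ and $(v,B'v)$ differ by at most $2\|B-B'\|$. By the min-max principle, replacing $B$ with $B'$ changes each $\sigma_i(z)$, $z\in\D_R$, by at most $4R\|B-B'\|$. So moving each of $E$ and $z\in\D_R$ by at most $R^{-10}$ changes $U_{X+E}(z)$ by at most
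\[
n(4R+1)R^{-10}/\eta\le2 .
\]
The same holds for $X'$. It is therefore enough to consider $E$ and $z$ in $R^{-10}$-nets of $\{E\in\cE:\|E\|\le R\}$ and of $\D_R$. By the volumetric bound, this leaves at most $(3R^{11})^{2k+2}\le R^{48k}$ pairs.

For a fixed pair, $U_{X+E}(z)-U_{X'+E}(z)$ is a bounded function of $2n$ independent rows, and it has mean zero. By part (i), changing one row alters it by at most $9\log R$. The bounded differences inequality \cite{McD} gives
\[
\P\big(|U_{X+E}(z)-U_{X'+E}(z)|\ge t\big)\le2\exp\Big(-\frac{t^2}{81\,n\log^2R}\Big).
\]
For $t=9\sqrt{51\,nk}\,\log^{3/2}R$, the union bound over the pairs is at most $2R^{-3k}\le R^{-2}$.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every non-empty $S\subset[n]^2$, apply Theorem \ref{thm:small} to the space $\cE_S$ of matrices supported on $S$. The exceptional events have total probability at most
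\[
\sum_{k\ge1}n^{2k}R^{-4(k+1)}\le R^{-1}.
\]
Assume that $\Omega_R$ occurs and that none of these events does. Let $B\ne X$, let $S$ be the set of positions where $B$ and $X$ differ, and let $k:=|S|=\ham(B,X)$. Both $B$ and $X$ belong to $X+\cE_S$. So hypothesis (ii) of Lemma \ref{lem:compare} holds for this pair with $K=2C_{\ref{thm:small}}k\Lambda$. Since $\rank(B-X)\le k$, Proposition \ref{prop:trunc}(i) gives hypothesis (i) with $K=9k\Lambda$. Lemma \ref{lem:compare}, with the larger of these two values, yields \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decouple}]
Apply Theorem \ref{thm:small} to $X$ and to $X'$, and apply Proposition \ref{prop:trunc}(ii). All three conclusions hold outside an event of probability at most
\[
2\P(\Omega_R^c)+2R^{-8}+R^{-2}\le2\P(\Omega_R^c)+R^{-1}.
\]
The result follows from Lemma \ref{lem:compare} with $B_1=X+E$ and $B_2=X'+E$.
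\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Take $M=0$, $N=X_n$ and $R=n^3$, with $n$ large. In model (i), $\xi$ is not constant, so $\cL(\xi,c)\le1-c$ for some $c\in(0,1)$. Then $\cL(\delta_{ij}\xi_{ij},c)\le1-cp_n$, and $X_n$ is $(R,1-cp_n)$-noisy. Moreover,
\[
\P(\Omega_R^c)\le R^{-2}\,\E\|X_n\|_\HS^2=n^{-5}.
\]
In model (ii), $X_n$ is $(R,1-q_n)$-noisy and $\Omega_R$ always holds. In both cases $\Lambda=O(q_n^{-1}\log^2n)$, so $k_n\Lambda=o(n)$. By Theorem \ref{thm:main} and the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eq:unif}
\sup_{B:\ \ham(B,X_n)\le k_n}\Big|\int f\,dL_B-\int f\,dL_{X_n}\Big|\longrightarrow0\qquad\text{for all }f\in C_c^2(\C).
\end{equation}
The hypothesis $k_n\ge1$ implies $nq_n/\log^2n\to\infty$. Hence $L_{X_n}\to\mu_{\rm circ}$ weakly in probability. In model (i) this is Theorem \ref{thm:RT}, and in model (ii) it is \cite[Theorem 1.7]{BR}. With \eqref{eq:unif}, this proves the corollary for test functions in $C_c^2(\C)$.

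Now let $g$ be bounded and continuous, and let $\varepsilon>0$. Choose $\chi\in C_c^2(\C)$ with $0\le\chi\le1$ and $\chi=1$ on $\D_1$. Choose $f\in C_c^2(\C)$ with $\|f-g\chi\|_\infty\le\varepsilon$. For every $B$,
\[
\Big|\int g\,d(L_B-\mu_{\rm circ})\Big|\le\Big|\int f\,d(L_B-\mu_{\rm circ})\Big|+\|g\|_\infty\Big|\int\chi\,d(L_B-\mu_{\rm circ})\Big|+2\varepsilon .
\]
Letting $n\to\infty$ and then $\varepsilon\to0$ gives the general case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The local circular law \cite[Theorem 2.2]{BYY} states that, for every fixed $D>0$, the bound \eqref{eq:local} holds for $B=X_n$ with probability $1-O(n^{-D})$. As in the previous proof, $X_n$ is $(n^3,1-c)$-noisy for large $n$, with $\P(\Omega_R^c)\le n^{-5}$ and $\Lambda=O(\log^2n)$. Also $\|\Delta f_n\|_1=\|\Delta f\|_1$ and $\|\Delta f_n\|_\infty\le n\|\Delta f\|_\infty$. By Theorem \ref{thm:main}, with probability $1-O(n^{-3})$,
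\[
|\Sigma_{f_n}(B)-\Sigma_{f_n}(X_n)|\le C\ham(B,X_n)\log^2n\qquad\text{for all }B.
\]
The triangle inequality gives \eqref{eq:local}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Bai} Z.~D. Bai. Circular law. \emph{Ann. Probab.} 25 (1997).
\bibitem{BS} Z.~D. Bai and J.~W. Silverstein. \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed. Springer, 2010.
\bibitem{BR} A. Basak and M. Rudelson. The circular law for sparse non-Hermitian matrices. \emph{Ann. Probab.} 47 (2019). arXiv:1707.03675.
\bibitem{BYY} P. Bourgade, H.-T. Yau and J. Yin. Local circular law for random matrices. \emph{Probab. Theory Related Fields} 159 (2014).
\bibitem{FLM} A. Ferber, K. Luh and G. McKinley. Resilience of the rank of random matrices. arXiv:1910.03619.
\bibitem{Fr} S. Friedland. Matrices with prescribed off-diagonal elements. \emph{Israel J. Math.} 11 (1972).
\bibitem{Gi} V.~L. Girko. The circular law. \emph{Teor. Veroyatnost. i Primenen.} 29 (1984).
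\bibitem{GT} F. G\"otze and A. Tikhomirov. The circular law for random matrices. \emph{Ann. Probab.} 38 (2010).
\bibitem{HS} Y. Han and Z. Song. A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. arXiv:2611.25547.
\bibitem{HH} Y. He and J. Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297.
\bibitem{Ma} J. Matou\v sek. \emph{Lectures on Discrete Geometry}. Springer, 2002.
\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989.
\bibitem{Mo} B.~C. Moore. Principal component analysis in linear systems: controllability, observability, and model reduction. \emph{IEEE Trans. Automat. Control} 26 (1981).
\bibitem{Od} A.~M. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. \emph{J. Combin. Theory Ser. A} 47 (1988).
\bibitem{OW} S. O'Rourke and P.~M. Wood. Quantitative results for banded Toeplitz matrices subject to random and deterministic perturbations. arXiv:2106.04785.
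\bibitem{PR} R. Pollack and M.-F. Roy. On the number of cells defined by a set of polynomials. \emph{C. R. Acad. Sci. Paris} 316 (1993).
\bibitem{RT} M. Rudelson and K. Tikhomirov. The sparse circular law under minimal assumptions. \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{RV} M. Rudelson and R. Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218 (2008).
\bibitem{SSS1} A. Sah, J. Sahasrabudhe and M. Sawhney. The sparse circular law, revisited. \emph{Bull. Lond. Math. Soc.} (2025).
\bibitem{SSS2} A. Sah, J. Sahasrabudhe and M. Sawhney. The limiting spectral law for sparse iid matrices. arXiv:2310.17635.
\bibitem{SV} B. Sudakov and V.~H. Vu. Local resilience of graphs. \emph{Random Structures Algorithms} 33 (2008).
\bibitem{TV} T. Tao and V. Vu. Random matrices: universality of ESDs and the circular law. With an appendix by M. Krishnapur. \emph{Ann. Probab.} 38 (2010).
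\bibitem{Wa} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} 133 (1968).
\bibitem{Won} W.~M. Wonham. On pole assignment in multi-input controllable linear systems. \emph{IEEE Trans. Automat. Control} 12 (1967).
\bibitem{Wo} P.~M. Wood. Universality and the circular law for sparse random matrices. \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{YC} Y. Yomdin and G. Comte. \emph{Tame Geometry with Application in Smooth Analysis}. Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
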